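\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hmargin=3cm,vmargin=3.5cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\nb}{\nabla}
\newcommand{\pr}{\partial}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Com}{Com}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prob}{Problem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]

\title{Isometric Embeddings of Class $C^{1,\alpha}$ in Linear Dimension}
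\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $\al<1$, we show that each closed Riemannian $n$-manifold has an isometric embedding of class $C^{1,\al}$ into $\R^d$ as soon as $d\geq 8n/(1-\al)$. The Gauss equation forces a dimension of order $n^2$ when $\al=1$, so $\al=1$ is the exponent at which the embedding dimension passes from linear to quadratic growth. We also reach every $\al<1/2$ in $\R^{3n}$, and every $\al<1/3$ in Whitney's dimension $2n$. The metric need only be of class $C^{2\al}$, and for this class of metrics the exponent $\al$ is optimal. In the earlier results known to us, any fixed positive exponent required a dimension at least of order $n^2$, and the exponent in $\R^{2n}$ was of order $1/n$. The proof joins Nash's iteration to a spatial form of the gluing approximation that Isett introduced to prove Onsager's conjecture.
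\end{abstract}

\tableofcontents

\part{Introduction}

Let $M$ be a smooth closed manifold of dimension $n\geq 2$ with a continuous Riemannian metric $g$. A $C^1$ map $u:M\to\R^d$ is \emph{isometric} if, in local coordinates,
\begin{equation}\label{eq:iso}
\pr_i u\cdot\pr_j u=g_{ij}.
\end{equation}
Equivalently, $u$ preserves the length of every curve. We write $du^2$ for the left hand side of \eqref{eq:iso}, and call $u$ \emph{short} if $du^2<g$ as quadratic forms.

If $u$ has bounded second derivatives, the Gauss equation expresses the curvature of $g$ through the second fundamental form of $u$. A count of parameters then shows that, for a general smooth metric, $d$ must be at least of order $n^2$ (Proposition~\ref{prop:gauss} below). Nash \cite{Nash56} proved that a dimension of this order is enough. The situation in the class $C^1$ is entirely different. By the theorem of Nash and Kuiper \cite{Nash54,Kui}, every short embedding into $\R^d$, $d>n$, is a uniform limit of $C^1$ isometric embeddings. With Whitney's embedding theorem \cite{Whi}, this gives a $C^1$ isometric embedding of $(M,g)$ into $\R^{2n}$.

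The study of the intermediate classes $C^{1,\al}$ goes back to Borisov (see \cite{Bor}), and the basic question is to find the pairs $(\al,d)$ for which the Nash--Kuiper theorem remains true. We refer to Gromov's survey \cite{Gro} for this circle of problems, and to \cite{DI} for the role of the exponent $1/2$, which Gromov has proposed as a threshold. Here we treat two forms of the question. Let $d(n,\al)$ be the least $d$ such that every smooth closed Riemannian $n$-manifold has an isometric embedding of class $C^{1,\al}$ into $\R^d$.

\begin{prob}[Growth of the Dimension]\label{prob:growth}
For which $\al\in(0,1)$ does $d(n,\al)$ grow linearly in $n$, as it does in the class $C^1$?
\end{prob}

\begin{prob}[Whitney's Dimension]\label{prob:whitney}
Is there an exponent $\al>0$, independent of $n$, for which $d(n,\al)\leq 2n$?
\end{prob}

In large codimension the fundamental result is due to K\"all\'en \cite{Kal}. He showed that a metric of class $C^\beta$, $0<\beta\leq 2$, has an isometric embedding of class $C^{1,\al}$ for every $\al<\beta/2$, and that $\beta/2$ cannot be exceeded in general. His method uses separate normal directions for each of the $n(n+1)/2$ components of the metric, so the codimension is at least quadratic in $n$.

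In codimension one, Conti, De Lellis and Sz\'ekelyhidi \cite{CDS} proved the local Nash--Kuiper theorem in Borisov's range $\al<1/(1+n+n^2)$. For surfaces this was raised to $1/5$ in \cite{DIS}, and both results were extended to closed manifolds in \cite{CS1}. The local exponent was then improved to $1/(1+n^2-n)$ by Cao, Hirsch and Inauen \cite{CHI}, and to $1/(2n-1)$ by Inauen \cite{Ina}.

The work closest to ours concerns intermediate codimension. Cao and Sz\'ekelyhidi \cite{CS2} constructed isometric embeddings into $\R^{2n}$ with $\al<1/(n+2)$ for $n\geq3$, and with $\al<1/3$ for $n=2$. Locally, Zhao \cite{Zha} obtained $\al<1/n$ for odd $n$ and $\al<1/(n+1)$ for even $n$, and Lewicka \cite{Lew2} obtained every $\al<1$ for surfaces in $\R^4$. For the Monge--Amp\`ere system, which is the small slope model of \eqref{eq:iso}, the exponent $1/(1+n(n+1)/k)$ in codimension $k$ appears in \cite{Lew1}, and every $\al<1$ is reached in codimension $n(n-1)/2+1$ in \cite{CHIL}. In all of these results, which are the strongest known to us, the exponent is $O(1/n)$ when the codimension is $O(n)$.

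We answer both problems by proving the following theorem.

\begin{thm}\label{thm:main}
Let $0<\al<1$, and let $g$ be a Riemannian metric of class\footnote{We write $C^\beta$ for $C^{0,\beta}$ if $0<\beta\leq1$, and for $C^{1,\beta-1}$ if $1<\beta\leq 2$.} $C^{2\al}$ on a smooth closed manifold $M$ of dimension $n\geq2$. Then $(M,g)$ has an isometric embedding of class $C^{1,\al}$ into $\R^d$ in each of the following cases:
\[
\text{\rm(i)}\ \ d\geq 2n,\ \al<\tfrac13;\qquad\quad
\text{\rm(ii)}\ \ d\geq 3n,\ \al<\tfrac12;\qquad\quad
\text{\rm(iii)}\ \ d\geq \frac{8n}{1-\al}.
\]
In each case, every smooth short embedding into $\R^d$ is a uniform limit of such embeddings.
\end{thm}

Together with the classical obstructions recalled in the Appendix, this gives two sharp statements.

\begin{cor}\label{cor:sharp}
{\rm(a)} For every $\al<1$ the dimension $d(n,\al)$ grows linearly in $n$, while $d(n,1)$ grows quadratically.

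{\rm(b)} Let $0<\beta<2/3$. Every closed $n$-manifold with a metric of class $C^\beta$ has an isometric embedding of class $C^{1,\beta/2}$ into $\R^{2n}$. The exponent $\beta/2$ cannot be increased, even in higher codimension. The dimension $2n$ cannot be decreased when $n$ is a power of $2$.
\end{cor}

As in all the constructions above, the embedding is the limit of an iteration. At each stage the error $g-du^2$ is written as a sum of \emph{primitive metrics} $A^2\,\xi\otimes\xi$, and each of these is produced by a wave that oscillates in the direction $\xi$ and points along a normal vector. Waves along orthogonal normal vectors hardly interact. Waves along the same normal vector interact strongly where they overlap, and must be given widely separated frequencies. A general error requires $n(n+1)/2$ primitive metrics. When only $O(n)$ normal vectors are available, some of them must therefore carry a number of waves proportional to $n$, and this is the source of the exponents of order $1/n$.

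Isett \cite{Ise} overcame a problem of the same kind for the Euler equations. Before adding any waves, he perturbs the approximate solution so that its error is concentrated in short, well separated intervals of time, and the equations hold in the gaps. Distinct waves then have disjoint supports. We carry this gluing approximation over to \eqref{eq:iso}. There is no time variable, so we concentrate each primitive metric in space, on a periodic family of thin walls perpendicular to $\xi$. The perturbation that does this is a small reparametrization. Walls with different normals must cross, but in general position at most $n$ of them pass through any point, however many directions are used. We show that the walls can be cut into overlapping pieces of $n$ colors so that pieces of the same color never meet. One normal vector for each color then suffices.

In contrast with \cite{Ise}, the equation cannot be made to hold exactly in the gaps, since a reparametrization does not remove curvature. The identity \eqref{eq:green} shows, however, that what remains is quadratic in the spacing of the walls. This is small enough to give the exponent $1/3$. For larger exponents we repeat the gluing at finer and finer scales, along new normal vectors. With Nash's spirals as the waves, each repetition reduces the error further without increasing the order of magnitude of the second derivatives.

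Several other ingredients are borrowed. Concentrating an error by an explicit oscillatory corrector is the form that the gluing idea takes, in the time variable, in the work of Cheskidov and Luo \cite{CL} and of Giri and Radu \cite{GR}. Our waves are the spirals of \cite{Nash54} and the corrugations of \cite{Kui}, the latter in the small slope form of \cite{LP}. Removing oscillatory terms by integration by parts, modulo symmetric gradients, is an idea of \cite{CHI}. Distributing successive steps among different normal directions follows \cite{Lew1}. The mollification step is that of \cite{CDS}, and the treatment of an error that vanishes at the edge of a chart is modeled on \cite{DI,CS1}. The coloring argument is in the spirit of classical dimension theory; compare \cite{Ost}.

Some questions remain open. We do not claim that $1/3$ and $1/2$ are the best exponents for smooth metrics in $\R^{2n}$ and $\R^{3n}$, and we do not know whether a single dimension $Cn$ serves for all $\al<1$. Our proof works in every codimension $k\geq1$, where it gives $\al<1/(1+2\lceil n/k\rceil)$ (Theorem~\ref{thm:general}), but for $k=1$ this does not improve on the local exponent of \cite{Ina}.

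\numberwithin{equation}{section}

\section{Organization of the Paper}
Section~\ref{sec:notation} fixes notation, and is followed by the Main Lemma, which solves a quadratic model of \eqref{eq:iso} approximately. Section~\ref{sec:sublemmas} reduces it to a Gluing Lemma and a Convex Integration Lemma. The first is proved in Sections~\ref{sec:walls}--\ref{sec:glue} and the second in Section~\ref{sec:waves}. In Section~\ref{sec:iteration} we iterate the Main Lemma inside a chart, and in Section~\ref{sec:mainproof} we deduce Theorem~\ref{thm:main}. The Appendix contains the obstructions needed for Corollary~\ref{cor:sharp}.

\section{Notation and Preliminaries}\label{sec:notation}

We write $k=d-n$ for the codimension and $|\cdot|$ for the Frobenius norm. For a scalar function $f$ we have $df^2=\nb f\otimes\nb f$. For a vector field $X$ we set $(\sym\nb X)_{ij}=\frac12(\pr_iX_j+\pr_jX_i)$.

For a smooth function or tensor field $F$ on an open set $O\subseteq\R^n$, we write $F\in S(K,\mu)$ if
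\[
\sup_O|\nb^jF|\leq C_jK\mu^j\qquad\text{for all } j\geq0.
\]
The constants $C_j$ never depend on $O$, $K$, $\mu$, or on the parameters $N$ and $\la$ below. In a lemma, the constants in the conclusion depend only on the dimensions, on the integer $p$ of Definition~\ref{defn:adm}, and on the constants in the hypotheses. The class $S(K,\mu)$ increases with $K$ and $\mu$. Differentiation maps it to $S(K\mu,\mu)$, and $S(K,\mu)\cdot S(K',\mu)\subseteq S(KK',\mu)$. If $F\in S(K,\mu)$ and $F\geq cK$ for a constant $c>0$, then $F^{1/2}\in S(K^{1/2},\mu)$.

Let $\F=\{e_i\}\cup\{e_i\pm e_j:i<j\}\subseteq\Z^n$. Every symmetric matrix $T$ satisfies
\begin{equation}\label{eq:decomp}
T=\sum_{\xi\in\F}b_\xi(T)\,\xi\otimes\xi,\qquad
b_{e_i\pm e_j}(T)=\frac{\tr T}{4n^2}\pm\frac{T_{ij}}2,\qquad
b_{e_i}(T)=T_{ii}-\frac{n-1}{2n^2}\tr T.
\end{equation}
The $b_\xi$ are linear, and $b_\xi(\Id)\geq 1/(4n)$. We fix $\si=\si(n)\in(0,1/10)$ such that
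\begin{equation}\label{eq:sigma}
|T-\Id|\leq9\si\quad\Longrightarrow\quad b_\xi(T)\geq\frac1{8n}\ \text{ for all }\xi\in\F.
\end{equation}

We denote by $F_\ell$ the mollification of $F$ at scale $\ell$ by a fixed smooth, even, nonnegative kernel of integral one supported in the unit ball. Set
\[
\osc_\ell F(x)=\sup_{|y-x|\leq\ell}|F(y)-F(x)|,\qquad \Com_\ell(u)=(du^2)_\ell-d(u_\ell)^2.
\]
The following standard estimates hold pointwise, for $j\geq1$:
\begin{align}
|F_\ell-F|&\leq\osc_\ell F, & |\nb^jF_\ell|&\leq C_j\ell^{-j}\osc_\ell F,\label{eq:moll}\\
|\Com_\ell(u)|&\leq(\osc_\ell\nb u)^2, & |\nb^j\Com_\ell(u)|&\leq C_j\ell^{-j}(\osc_\ell\nb u)^2.\label{eq:com}
\end{align}
To obtain \eqref{eq:com} at a point $x$, note that $\Com_\ell(u)$ is positive semidefinite and does not change when the constant matrix $\nb u(x)$ is subtracted from $\nb u$; compare \cite{CDS}. Since the kernel is even, we also have $|F_\ell-F|\leq C\|F\|_{C^\beta}\ell^\beta$ for $0<\beta<2$.

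\part{The Main Lemma and Sublemmas}

Let $U$ be an immersion with orthonormal normal frame $\nu_1,\dots,\nu_k$ and second fundamental forms $B_a=\nu_a\cdot\nb^2U$. If we add to $U$ a small normal field $\sum_af_a\nu_a$ and a smaller tangential field, the induced metric changes to leading order by $Q(f)+\sym\nb W$, where $W$ represents the tangential field and
\begin{equation}\label{eq:Q}
Q(f)=\sum_{a=1}^k\big(df_a^2-2f_aB_a\big).
\end{equation}
The Main Lemma prescribes this change up to an error $N^{-2p}$, at the price of second derivatives of size $N^s$. The possible values of $p$ and $s$ depend on the codimension.

\begin{defn}\label{defn:adm}
A pair $(p,s)$ of positive integers is {\bf admissible} in codimension $k$ if one of the following holds:
\[
\text{(a)}\ \ p=1,\ s=2\lceil n/k\rceil;\qquad
\text{(b)}\ \ k\geq2n,\ s=p+1;\qquad
\text{(c)}\ \ k\geq2np,\ s=4.
\]
\end{defn}

\begin{lem}[The Main Lemma]\label{lem:main}
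Let $(p,s)$ be admissible and $c_0>0$. Let $D,B_1,\dots,B_k\in S(1,1)$ be symmetric matrix fields on an open set $O\subseteq\R^n$, with $b_\xi(D)\geq c_0$ for all $\xi\in\F$. There are constants $C$ and $N_0$ such that for every $N\geq N_0$ there exist smooth $f:O\to\R^k$ and $W:O\to\R^n$ with
\begin{gather}
|Q(f)+\sym\nb W-D|\leq CN^{-2p},\label{eq:mainerr}\\
|f|+|\nb f|\leq C,\qquad|\nb^2f|\leq CN^s,\qquad |W|+|\nb W|+|\nb^2W|\leq C_N.\label{eq:mainbds}
\end{gather}
Here $C$ and $N_0$ depend only on $n,k,p,c_0$ and the constants implicit in $S(1,1)$, and $C_N$ depends in addition on $N$.
\end{lem}

\section{The Main Sublemmas}\label{sec:sublemmas}

Call a family of functions $(A_\xi)_{\xi\in\F}$ {\bf separated} if the supports of its members are pairwise disjoint. The first sublemma replaces an error by $n$ separated families of primitive metrics, indexed by a \emph{color} $c\in\{1,\dots,n\}$.

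\begin{lem}[The Gluing Lemma]\label{lem:glue}
Let $T\in S(\ep,\mu)$ be a symmetric matrix field with $b_\xi(T)\geq c_1\ep$ for all $\xi\in\F$, where $c_1>0$. For every $N\geq1$ there are $n$ separated families $(A_{\xi,c})_{\xi\in\F}$ in $S(\ep^{1/2},N\mu)$ and a vector field $X\in S(\ep/(N\mu),N\mu)$ such that
\begin{equation}\label{eq:glue}
\sum_{c=1}^n\sum_{\xi\in\F}A_{\xi,c}^2\,\xi\otimes\xi+\sym\nb X-T\in S(\ep N^{-2},N\mu).
\end{equation}
\end{lem}

The second sublemma realizes one separated family, using either one function or two.

\begin{lem}[The Convex Integration Lemma]\label{lem:waves}
Let $(A_\xi)_{\xi\in\F}$ be a separated family in $S(K,\mu)$, let $P=\sum_\xi A_\xi^2\,\xi\otimes\xi$, and let $\la\geq\mu$.

\emph{(Corrugation.)} There are a function $\om\in S(K/\la,\la)$ and a vector field $X\in S(K^2/\la,\la)$ with
\begin{equation}\label{eq:corr}
d\om^2-\sym\nb X-P\in S(K^2\mu^2/\la^2,\la).
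\end{equation}

\emph{(Spiral.)} There are two functions $\om_1,\om_2\in S(K/\la,\la)$ with
\begin{equation}\label{eq:spiral}
d\om_1^2+d\om_2^2-P\in S(K^2\mu^2/\la^2,\mu).
\end{equation}
\end{lem}

The errors in \eqref{eq:corr} and \eqref{eq:spiral} have the same size, but the second has the lower frequency $\mu$. This difference allows us to pass the exponent $1/2$.

\begin{proof}[Proof of Lemma~\ref{lem:main}]
If one component $f_a$ of $f$ is replaced by $f_a+\om$, then $Q(f)$ increases by
\begin{equation}\label{eq:increment}
d\om^2-2\om\,(B_a+\nb^2f_a)+\sym\nb(2\om\nb f_a).
\end{equation}
We start from $f=0$ and carry out $p$ rounds, numbered $j=0,\dots,p-1$. Set $\ep_j=N^{-2j}$. Round $j$ has a frequency $\mu_j\geq1$ and a target $T_j$, both specified below, such that
\begin{equation}\label{eq:target}
T_j\in S(\ep_j,\mu_j),\qquad b_\xi(T_j)\geq\tfrac12c_0\ep_j\quad\text{for all }\xi\in\F.
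\end{equation}
In round $j$ we apply Lemma~\ref{lem:glue} to $T_j$ and obtain $n$ separated families in $S(N^{-j},N\mu_j)$. To each family we apply Lemma~\ref{lem:waves} with some $\la\geq N^2\mu_j$. This produces waves
\begin{equation}\label{eq:wave}
\om\in S(N^{-j}/\la,\la),
\end{equation}
each of which we add to one component of $f$. By \eqref{eq:increment}, the round increases $Q(f)$ by the sum of $T_j$, a symmetric gradient, and errors of three kinds:
\begin{itemize}
\item the \emph{gluing error} \eqref{eq:glue}, which lies in $S(\ep_{j+1},N\mu_j)$;
\item the \emph{amplitude errors} \eqref{eq:corr} or \eqref{eq:spiral}, which lie in $S(\ep_{j+1},\la)$ for corrugations and in $S(\ep_{j+1},N\mu_j)$ for spirals;
\item the \emph{curvature errors} $-2\om(B_a+\nb^2f_a)$, where $f_a$ is the component just before $\om$ is added.
\end{itemize}
Each error from round $j$ will be assigned to an index $i>j$. Writing $E_i$ for the sum of the errors assigned to $i$, we will arrange that
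\begin{equation}\label{eq:assign}
E_i\in S(\ep_i,\mu_i)\ \text{ for } 1\leq i<p,\qquad |E_i|\leq C\ep_p\ \text{ for } i\geq p,\qquad|\nb^2f|\leq CN^s.
\end{equation}

\emph{Case (a).} There is one round, with $\mu_0=1$. Split the colors into $L=\lceil n/k\rceil$ batches of at most $k$ colors. For the colors of batch $l=1,\dots,L$, use corrugations with $\la=N^{2l}$, added to distinct components. When batch $l$ is added, we have $|\om|\leq CN^{-2l}$ and $|B_a+\nb^2f_a|\leq CN^{2l-2}$. Thus every error is bounded by $CN^{-2}$, and we assign them all to $i=1$. At the end $|\nb^2f|\leq CN^{2L}$.

\emph{Case (b).} Take $\mu_j=N^{2j}$, and use corrugations with $\la=\mu_{j+1}$. The wave of color $c$ is added to $f_c$ when $j$ is even and to $f_{n+c}$ when $j$ is odd. By \eqref{eq:wave}, the waves of round $j$ satisfy
\[
\om\in S(N^{-3j-2},\mu_{j+1}),\qquad\nb^2\om\in S(N^{j+2},\mu_{j+1}).
\]
A component used in round $j$ contains only waves from rounds $j-2,j-4,\dots$, so $B_a+\nb^2f_a\in S(N^j,\mu_j)$. Hence errors of all three kinds lie in $S(\ep_{j+1},\mu_{j+1})$, and we assign them to $j+1$. At the end $|\nb^2f|\leq CN^{p+1}$.

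\emph{Case (c).} Take $\mu_j=N^{j+2}$, and use spirals with $\la=\mu_{j+2}$. There are $2np\leq k$ waves in all, and each is placed in its own component. Since $N\mu_j=\mu_{j+1}$, the gluing and amplitude errors of round $j$ lie in $S(\ep_{j+1},\mu_{j+1})$, and we assign them to $j+1$. By \eqref{eq:wave},
\[
\om\in S(N^{-2j-4},N^{j+4})=S(\ep_{j+2},\mu_{j+2}).
\]
The curvature errors equal $-2\om B_a$ and lie in this same class, so we assign them to $j+2$. In every round $|\nb^2\om|\leq CN^4$.

It remains to specify the targets. We set
\[
T_0=D-\sum_{j=1}^{p-1}\Lambda_j\ep_j\,\Id,\qquad T_j=\Lambda_j\ep_j\,\Id-E_j\quad(1\leq j<p),
\]
where the constants $\Lambda_j$ are chosen as follows. Suppose for the moment that $|T_0-D|\leq1$ and $b_\xi(T_0)\geq c_0/2$. Since $T_0-D$ is constant, \eqref{eq:target} then holds for $j=0$ with constants independent of $N$ and of all the $\Lambda_j$. Inductively, the constants in the bound \eqref{eq:assign} for $E_j$ depend on $\Lambda_1,\dots,\Lambda_{j-1}$, but not on $N$ or the remaining $\Lambda_i$. We can therefore fix $\Lambda_j$ so large that $b_\xi(T_j)\geq c_0\ep_j$, which gives \eqref{eq:target}. Once all the $\Lambda_j$ are fixed, we take $N_0$ so large that the two assumptions on $T_0$ hold for $N\geq N_0$.

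Summing over the rounds, we find a vector field $W$ such that
\[
Q(f)+\sym\nb W=\sum_{j<p}T_j+\sum_{i\geq1}E_i=D+\sum_{i\geq p}E_i.
\]
With \eqref{eq:assign}, this proves \eqref{eq:mainerr} and the bound for $\nb^2f$. The bounds for $f$ and $\nb f$ follow from \eqref{eq:wave}. Finally, $W$ is a signed sum of boundedly many of the fields $X$ from the sublemmas and the fields $2\om\nb f_a$. Their derivatives of order at most two are bounded by constant multiples of powers of $N$.
\end{proof}

\part{The Gluing Sublemma}

\section{Coloring the Walls}\label{sec:walls}

Let $\T^n=\R^n/\Z^n$. A \emph{wall} with normal $\xi\in\F$ is a set $\{x\in\T^n:\xi\cdot x=t\}$, where $t\in\R/\Z$.

\begin{prop}\label{prop:color}
For each $\xi\in\F$ there are a wall $H_\xi$ with normal $\xi$ and compact sets $Y_{\xi,1},\dots,Y_{\xi,n}$ with union $H_\xi$, such that $Y_{\xi,c}\cap Y_{\xi',c}=\emptyset$ whenever $\xi\neq\xi'$.
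\end{prop}

\begin{proof}
For an integer $j\geq0$, say that a compact set has \emph{size} $j$ if its $j$-dimensional Hausdorff measure is finite. For $j<0$, say that it has size $j$ if it is empty. We use the following fact.
\begin{quote}
$(*)$ If $Z\subseteq\T^n$ has size $j$ and $F$ is a Lipschitz map from $\T^n$ to $\R^i$ or $\T^i$, then $Z\cap F^{-1}(t)$ has size $j-i$ for almost every $t$.
\end{quote}
For $i\leq j$ this follows from Eilenberg's inequality \cite[2.10.25]{Fed}. For $i>j$ it holds because $F(Z)$ is a null set.

We place and color the walls one at a time. Let $Z_c$ be the union of the sets of color $c$ chosen so far. For a set $\Gamma$ of colors put $Z_\Gamma=\bigcap_{c\in\Gamma}Z_c$, with $Z_\emptyset=\T^n$. We maintain the property
\begin{equation}\label{eq:generalpos}
Z_\Gamma\text{ has size }n-|\Gamma|\text{ for every }\Gamma\subseteq\{1,\dots,n\}.
\end{equation}
It holds at the start, when all the $Z_c$ are empty.

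Let $\xi$ be the next direction. By $(*)$, we can choose a wall $H$ with normal $\xi$ such that $H\cap Z_\Gamma$ has size $n-1-|\Gamma|$ for every $\Gamma$. In particular, no point of $H$ lies in all $n$ of the sets $Z_c$. Define $d_c=\min(1,\dist(\cdot,Z_c))$, with $d_c=1$ if $Z_c$ is empty. By compactness there is $\kappa>0$ such that $\max_cd_c\geq2\kappa$ on $H$. For $t\in[0,\kappa]^n$ set
\[
Y_c=\Big\{x\in H:\ d_c(x)+t_c=\max_{c'}\big(d_{c'}(x)+t_{c'}\big)\Big\}.
\]
These compact sets cover $H$. On $Y_c$ we have $d_c\geq\kappa$, so $Y_c$ does not meet $Z_c$.

We claim that for almost every $t$ the sets $Z_c\cup Y_c$ again satisfy \eqref{eq:generalpos}. Expanding the intersections, it suffices to show that $Z_\Gamma\cap\bigcap_{c\in\Gamma'}Y_c$ has size $n-|\Gamma|-|\Gamma'|$ whenever $\Gamma'$ is nonempty and disjoint from $\Gamma$. Fix $c'\in\Gamma'$. The set in question lies in the part of $H\cap Z_\Gamma$ where
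\[
d_c-d_{c'}=t_{c'}-t_c\qquad\text{for all }c\in\Gamma'\setminus\{c'\}.
\]
These equations define a level set of a Lipschitz map into $\R^{|\Gamma'|-1}$, and the level is a surjective linear function of $t$. By $(*)$, for almost every $t$ the set has size $(n-1-|\Gamma|)-(|\Gamma'|-1)$, as claimed. We fix such a $t$ and put $H_\xi=H$ and $Y_{\xi,c}=Y_c$.
\end{proof}

We next thicken the walls.

\begin{prop}\label{prop:profiles}
There are $\gamma_\xi\in C^\infty(\R/\Z)$ with $\int_0^1\gamma_\xi^2=1$, and $n$ separated families $(\psi_{\xi,c})_{\xi\in\F}$ in $C^\infty(\T^n)$, such that
\begin{equation}\label{eq:profiles}
\sum_{c=1}^n\psi_{\xi,c}(x)^2=\gamma_\xi(\xi\cdot x)^2\qquad\text{for all }\xi\in\F.
\end{equation}
\end{prop}

\begin{proof}
For each $c$ the compact sets $Y_{\xi,c}$ are pairwise disjoint, so there is a separated family of smooth functions $\chi_{\xi,c}$ with $\chi_{\xi,c}=1$ on $Y_{\xi,c}$. Write $H_\xi=\{\xi\cdot x=t_\xi\}$. The sum $\sum_c\chi_{\xi,c}^2$ is at least $1$ on $H_\xi$, hence at least $1/2$ whenever $\xi\cdot x$ lies in a small open interval around $t_\xi$. Choose $\gamma_\xi$ supported in this interval with $\int_0^1\gamma_\xi^2=1$, and set
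\[
\psi_{\xi,c}(x)=\gamma_\xi(\xi\cdot x)\,\chi_{\xi,c}(x)\Big(\sum_{c'}\chi_{\xi,c'}(x)^2\Big)^{-1/2},
\]
extended by zero.
\end{proof}

These functions depend only on $n$. We regard them as periodic functions on $\R$ and $\R^n$.

\section{The Gluing Construction}\label{sec:glue}

For any two smooth functions $b$ and $\Phi$,
\begin{equation}\label{eq:green}
b\,\nb^2\Phi=\sym\nb\big(b\nb\Phi-\Phi\nb b\big)+\Phi\,\nb^2b,
\end{equation}
because the terms $\sym(\nb b\otimes\nb\Phi)$ cancel. Thus, modulo a symmetric gradient, two derivatives can be moved from a rapidly oscillating factor onto a slowly varying one.

\begin{proof}[Proof of Lemma~\ref{lem:glue}]
Write $b_\xi=b_\xi(T)\in S(\ep,\mu)$, and define
\[
A_{\xi,c}(x)=b_\xi(x)^{1/2}\,\psi_{\xi,c}(N\mu x).
\]
For each $c$ this is a separated family, and it lies in $S(\ep^{1/2},N\mu)$ because $b_\xi\geq c_1\ep$. Since $1-\gamma_\xi^2$ has mean zero, there is a smooth periodic function $\Theta_\xi$ with $\Theta_\xi''=1-\gamma_\xi^2$. Set
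\[
\Phi_\xi(x)=(N\mu)^{-2}\,\Theta_\xi(N\mu\,\xi\cdot x)\in S\big((N\mu)^{-2},N\mu\big).
\]
By \eqref{eq:decomp}, \eqref{eq:profiles} and \eqref{eq:green},
\[
T-\sum_{c,\xi}A_{\xi,c}^2\,\xi\otimes\xi=\sum_\xi b_\xi\nb^2\Phi_\xi=\sym\nb X+\sum_\xi\Phi_\xi\nb^2b_\xi,
\]
where $X=\sum_\xi(b_\xi\nb\Phi_\xi-\Phi_\xi\nb b_\xi)\in S(\ep/(N\mu),N\mu)$. As $\nb^2b_\xi\in S(\ep\mu^2,\mu)$, the last sum lies in $S(\ep N^{-2},N\mu)$.
\end{proof}

\part{Convex Integration and the Iteration}

\section{Corrugations and Spirals}\label{sec:waves}

\begin{proof}[Proof of Lemma~\ref{lem:waves}]
The functions constructed for a direction $\xi$ will be supported in $\supp A_\xi$. Since the family is separated, their sums over $\xi$ produce no cross terms. It therefore suffices to treat a single amplitude $A=A_\xi$. Write $\vartheta=\la\,\xi\cdot x$.

For the spiral, take $\om_1=\la^{-1}A\cos\vartheta$ and $\om_2=\la^{-1}A\sin\vartheta$. Then
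\[
d\om_1^2+d\om_2^2=A^2\,\xi\otimes\xi+\la^{-2}dA^2,
\]
and $dA^2\in S(K^2\mu^2,\mu)$.

For the corrugation, take
\[
\om=\frac{\sqrt2}{\la}A\sin\vartheta,\qquad X=\frac{\sin2\vartheta}{2\la}A^2\xi-\frac{\cos2\vartheta}{4\la^2}\nb(A^2).
\]
Differentiating, we find
\begin{align*}
d\om^2&=(1+\cos2\vartheta)A^2\,\xi\otimes\xi+\frac{\sin2\vartheta}{\la}\sym\big(\nb(A^2)\otimes\xi\big)+\frac{2\sin^2\vartheta}{\la^2}dA^2,\\
\sym\nb X&=\cos2\vartheta\,A^2\,\xi\otimes\xi+\frac{\sin2\vartheta}{\la}\sym\big(\nb(A^2)\otimes\xi\big)-\frac{\cos2\vartheta}{4\la^2}\nb^2(A^2).
\end{align*}
The difference is $A^2\,\xi\otimes\xi$ plus a term in $S(K^2\mu^2/\la^2,\la)$. The bounds for the waves and for $X$ follow from $\la\geq\mu$.
\end{proof}

This completes the proof of the Main Lemma.

\section{Iteration of the Main Lemma}\label{sec:iteration}

Fix an admissible pair $(p,s)$, an exponent $0<\al<p/(p+s)$, and the integer $r=\lceil2/(1-\al)\rceil$. The next proposition adds a compactly supported term to the induced metric, with no loss in the H\"older exponent.

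\begin{prop}\label{prop:local}
There are $C_*,\de_*>0$, depending only on $n,d,p,s,\al$, with the following property. Let $\Omega\subseteq\R^n$ be a closed ball. Let $u\in C^{1,\al}(\Omega;\R^d)$ and a symmetric matrix field $h$ satisfy
\[
du^2,\ h\in C^{2\al}(\Omega),\qquad\tfrac12\Id\leq du^2\leq2\,\Id,\qquad|h-\Id|\leq\si.
\]
Let $\varphi:\Omega\to[0,1]$ be smooth and supported in the interior of $\Omega$, let $0<\de_0\leq\de_*$, and let $\epsilon>0$. Then there is $\tilde u\in C^{1,\al}(\Omega;\R^d)$, equal to $u$ outside $\supp\varphi$, such that
\[
d\tilde u^2=du^2+\de_0\varphi^rh,\qquad|\nb\tilde u-\nb u|\leq C_*\de_0^{1/2},\qquad|\tilde u-u|\leq\epsilon.
\]
\end{prop}

The proof occupies the rest of this section.

\subsection{Parameters and Inductive Estimates}

Choose a real number $p'$ with $\al s/(1-\al)<p'<p$, and set
\[
\tau=N^{-2p'},\qquad\de_q=\de_0\tau^q,\qquad\ell_q=\ell_0\tau^{q/(2\al)}.
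\]
The choice of $p'$ ensures that
\begin{equation}\label{eq:Nlarge}
N^{-2p}/\tau\to0\quad\text{and}\quad N^s\tau^{1/(2\al)}/\tau^{1/2}\to0\qquad\text{as }N\to\infty.
\end{equation}
We first fix $N$ large, with $\tau\leq1/20$, and then $\de_*\leq 1$ small. Both are independent of the data $\Omega,u,h,\varphi,\de_0,\epsilon$. Last, we choose $\ell_0\leq1$ small depending on everything else.

Constants $C$, and those implicit in $S(\cdot,\cdot)$, depend only on $n,d,p,s,\al$. Constants $C_N$ may also depend on $N$. We write $o(1)$ for a quantity that tends to zero as $\ell_0\to0$, uniformly in $x$ and $q$, with $N$ and the data fixed. Since $\de_q=\de_0(\ell_q/\ell_0)^{2\al}$ and $2\al/r\leq1-\al$, we have
\begin{equation}\label{eq:small}
\ell_q^{2\al}=o(\de_q),\qquad\ell_q^{1-\al}\de_q^{-1/r}=o(1).
\end{equation}

Set
\[
w=\de_0\varphi^r,\qquad G=du^2+wh\in C^{2\al},\qquad G_q=G-\min(w,\de_q)\,h.
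\]
Then $G_q=du^2$ wherever $w\leq\de_q$. In particular $G_0=du^2$. Starting from $u_0=u$, we construct maps $u_q\in C^1(\Omega;\R^d)$ such that
\begin{align}
u_q&=u\quad\text{on }\{w<\de_q/2\},\label{H1}\\
|du_q^2-G_q|&\leq\si\de_q,\label{H2}\\
|\nb u_q(x)-\nb u_q(y)|&\leq\si\de_q^{1/2}\quad\text{whenever }|x-y|\leq\ell_q,\label{H3}\\
|\nb u_{q}-\nb u_{q-1}|\leq C_1\de_{q-1}^{1/2},&\qquad|u_{q}-u_{q-1}|\leq C_1\ell_{q-1}\quad\text{if } q\geq1.\label{H4}
\end{align}
Here $C_1$ is a constant of the same type as $C$. For $q=0$ these properties hold when $\ell_0$ is small.

Assume them up to the index $q$, and abbreviate $\de=\de_q$ and $\ell=\ell_q$. Summing \eqref{H4} gives
\begin{equation}\label{eq:close}
|\nb u_q-\nb u|\leq2C_1\de_0^{1/2}.
\end{equation}
Since $|\nb w|\leq r|\nb\varphi|\,w^{1-1/r}$, it follows from \eqref{eq:small} that
\begin{equation}\label{eq:wslow}
|\nb w|=o(\de\ell^{\al-1})\ \text{ on }\{w\leq\de\},\qquad\osc_\ell\min(w,\de)=o(\de).
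\end{equation}
Fix an open ball $O\supseteq\supp\varphi$ whose closure lies in the interior of $\Omega$. We take $\ell_0$ smaller than $\dist(\supp\varphi,\pr O)$ and $\dist(O,\pr\Omega)$. All mollified quantities are considered on $O$.

\subsection{The Regularization Step}

Define
\[
U=(u_q)_\ell,\qquad R=(G_q)_\ell-dU^2=(G_q-du_q^2)_\ell+\Com_\ell(u_q).
\]
From \eqref{eq:moll}, \eqref{eq:com}, \eqref{H2} and \eqref{H3} we obtain
\begin{equation}\label{eq:Ubds}
|\nb U-\nb u_q|\leq\si\de^{1/2},\qquad\nb^2U\in S(\de^{1/2}\ell^{-1},\ell^{-1}),\qquad R\in S(\de,\ell^{-1}),\qquad|R|\leq2\si\de.
\end{equation}
Because $G$ and $h$ are of class $C^{2\al}$, the estimates \eqref{eq:small} and \eqref{eq:wslow} give
\begin{equation}\label{eq:Gmoll}
dU^2+R=(G_q)_\ell=G_q+o(\de).
\end{equation}
If $w(x)\leq\de/3$, then by \eqref{eq:wslow} the closed ball of radius $\ell$ around $x$ lies in $\{w<\de/2\}$, where $u_q=u$ and $G_q=du^2$. Using $u\in C^{1,\al}$ and \eqref{eq:small}, we conclude that on $\{w\leq\de/3\}$,
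\begin{equation}\label{eq:outer}
|U-u|\leq C\|u\|_{C^{1,\al}}\ell^{1+\al},\qquad|\nb U-\nb u|+\ell|\nb^2U|=o(\de^{1/2}),\qquad |R|+|dU^2-du^2|=o(\de).
\end{equation}

We also need a normal frame for $U$. For $P\in\R^{d\times n}$ and $\nu\in\R^{d\times k}$, let $\Psi(P,\nu)$ be obtained by projecting the columns of $\nu$ onto the orthogonal complement of the range of $P$ and applying the Gram--Schmidt process. This map is smooth, with bounded derivatives, on a fixed neighborhood of the compact set
\[
\big\{(P,\nu):\ \tfrac12\Id\leq P^TP\leq2\,\Id,\ \ P^T\nu=0,\ \ \nu^T\nu=\Id\big\}.
\]
Since $\Omega$ is contractible, $u$ has a continuous orthonormal normal frame. Approximating it by a smooth field and applying $\Psi(\nb u,\cdot)$, we get such a frame $\nu^0$ of class $C^\al$. Note that $\osc_\ell\nu^0=o(\de^{1/2})$. By \eqref{eq:close} and \eqref{eq:Ubds}, for small $\de_*$ and $\ell_0$ we have $dU^2\geq\frac14\Id$, and we may define
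\[
(\nu_1,\dots,\nu_k)=\Psi\big(\nb U,(\nu^0)_\ell\big),\qquad\Pi=\nb U\,(dU^2)^{-1},\qquad B_a=\nu_a\cdot\nb^2U.
\]
The $\nu_a$ are orthonormal and normal to $U$, and $\nb U^T\Pi=\Id$. The chain rule, \eqref{eq:moll} and \eqref{eq:Ubds} give
\begin{equation}\label{eq:frame}
|\Pi|\leq C,\qquad\nb\nu_a,\ \nb\Pi,\ B_a\in S(\de^{1/2}\ell^{-1},\ell^{-1}).
\end{equation}

\subsection{The Correction}

We have $G_{q+1}=G_q+\rho h$, where $\rho=\max(\min(w,\de)-\tau\de,0)$. The Main Lemma requires a target that is bounded below, so we factor $\rho=\theta^2\tilde\rho$ with
\[
\tilde\rho=\max(\rho,\de/4),\qquad\theta=\min(1,4\rho/\de)^{1/2}.
\]
By \eqref{eq:wslow}, $\osc_\ell\tilde\rho=o(\de)$ and $\osc_\ell\theta=o(1)$. Set $\eta=\theta_\ell$. Then
\begin{equation}\label{eq:eta}
|\eta-\theta|+\ell|\nb\eta|+\ell^2|\nb^2\eta|=o(1).
\end{equation}
The function $\theta$ equals $1$ where $w\geq3\de/10$ and vanishes where $w\leq\tau\de$. Hence, by \eqref{eq:wslow},
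\begin{equation}\label{eq:etasupp}
\eta=1\ \text{ on }\{w\geq\de/3\},\qquad\eta=0\ \text{ on }\{w\leq\tfrac78\tau\de\}.
\end{equation}
Define
\[
D=(\tilde\rho h)_\ell+R\in S(\de,\ell^{-1}).
\]
Since $\tilde\rho_\ell\geq\de/4$, we have $|D-\tilde\rho_\ell\,\Id|\leq\si\tilde\rho_\ell+2\si\de\leq9\si\tilde\rho_\ell$. By \eqref{eq:sigma}, it follows that $b_\xi(D)\geq\de/(32n)$.

We apply the Main Lemma on $\ell^{-1}O$ to the fields $\de^{-1}D(\ell\,\cdot)$ and $\de^{-1/2}\ell B_a(\ell\,\cdot)$, which lie in $S(1,1)$. Call the result $(\hat f,\hat W)$, and put $f(x)=\de^{1/2}\ell\hat f(x/\ell)$ and $W(x)=\de\ell\hat W(x/\ell)$. Then
\begin{gather}
\Big|\sum_a(df_a^2-2f_aB_a)+\sym\nb W-D\Big|\leq CN^{-2p}\de,\label{eq:model}\\
\ell^{-1}|f|+|\nb f|\leq C\de^{1/2},\qquad\ell|\nb^2f|\leq CN^s\de^{1/2},\qquad\ell^{-1}|W|+|\nb W|+\ell|\nb^2W|\leq C_N\de.\label{eq:fW}
\end{gather}
The correction is
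\[
V=\eta\sum_af_a\nu_a+\tfrac12\eta^2\,\Pi W.
\]
By \eqref{eq:frame}, \eqref{eq:eta} and \eqref{eq:fW},
\begin{equation}\label{eq:gradV}
\Big|\nb V-\sum_a\nu_a\otimes\nb(\eta f_a)\Big|\leq C_N\de.
\end{equation}
If $\de_*$ is so small that $C_N\de_*^{1/2}\leq1$, the same estimates give
\begin{equation}\label{eq:Vbds}
\ell^{-1}|V|+|\nb V|\leq C\de^{1/2},\qquad\ell|\nb^2V|\leq CN^s\de^{1/2}.
\end{equation}

Finally we join $U$ to $u_q$. Fix a smooth $\chi:\R\to[0,1]$ that vanishes on $(-\infty,1/2]$ and equals $1$ on $[3/4,\infty)$. Put $\zeta=\chi(w/(\tau\de))$, and define
\begin{equation}\label{eq:new}
u_{q+1}=u_q+\zeta(U-u_q)+V.
\end{equation}
The last two terms vanish on $\{w<\tau\de/2\}$ and are extended by zero outside $O$. Thus \eqref{H1} holds for $q+1$. On the support of $\nb\zeta$ we have $w\leq\tau\de$, so \eqref{eq:wslow}, \eqref{eq:outer} and \eqref{eq:small} give
\begin{equation}\label{eq:cutoff}
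|U-u_q|\,|\nb\zeta|=o(\ell^{2\al})=o(\de).
\end{equation}
Together with \eqref{eq:Ubds} and \eqref{eq:Vbds}, this proves \eqref{H4} for $q+1$. The resulting constant $C_1$ is independent of $q$ and $N$, because the previous value of $C_1$ entered only through the smallness of $\de_*$.

\subsection{The Error Terms}

We verify \eqref{H2} for $q+1$ on two open sets that cover $O$. Outside $O$ it is trivial.

On $\{w<\frac78\tau\de\}$ we have $V=0$, $u_q=u$ and $G_{q+1}=du^2$. By \eqref{eq:cutoff} and \eqref{eq:outer},
\[
du_{q+1}^2=(1-\zeta)\,du^2+\zeta\,dU^2-\zeta(1-\zeta)\,d(U-u)^2+o(\de)=G_{q+1}+o(\de).
\]

On $\{w>\frac34\tau\de\}$ we have $u_{q+1}=U+V$. Since $\nb U^TV=\frac12\eta^2W$, the product rule gives
\[
du_{q+1}^2-dU^2=\sym\nb(\eta^2W)-2V\cdot\nb^2U+dV^2.
\]
The tangential part of $V$ contributes at most $C_N\de^{3/2}$ to $V\cdot\nb^2U$. By \eqref{eq:gradV}, $dV^2$ differs from $\sum_ad(\eta f_a)^2$ by at most $C_N\de^{3/2}$. The terms in which a derivative falls on $\eta$ are $o(\de)$, by \eqref{eq:eta} and \eqref{eq:fW}. Hence, up to an error bounded by $C_N\de^{3/2}+o(\de)$, the difference $du_{q+1}^2-dU^2$ equals
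\begin{equation}\label{eq:leading}
\eta^2\Big(\sum_a(df_a^2-2f_aB_a)+\sym\nb W\Big)-2\eta(1-\eta)\sum_af_aB_a.
\end{equation}
Where $\eta\neq1$ we have $w<\de/3$ by \eqref{eq:etasupp}, and there \eqref{eq:outer} shows that $f_aB_a=o(\de)$ and $R=o(\de)$. The last term of \eqref{eq:leading} is therefore $o(\de)$ everywhere, and
\[
\eta^2D=\theta^2\tilde\rho h+R+o(\de)=\rho h+R+o(\de).
\]
Combining these facts with \eqref{eq:model} and \eqref{eq:Gmoll}, we obtain on both sets
\begin{equation}\label{eq:newerr}
|du_{q+1}^2-G_{q+1}|\leq\big(CN^{-2p}+C_N\de_*^{1/2}+o(1)\big)\de.
\end{equation}

We turn to \eqref{H3}. Let $|x-y|\leq\ell_{q+1}$. If neither point lies in $\supp\varphi$, then $\nb u_{q+1}=\nb u$ at both, and the difference is $o(\de^{1/2})$. Otherwise both points lie in the ball $O$. There
\[
u_{q+1}=U+V+(1-\zeta)(u-U),
\]
and the gradient of the last term is $o(\de^{1/2})$ by \eqref{eq:outer} and \eqref{eq:cutoff}. The second derivatives of $U+V$ are controlled by \eqref{eq:Ubds} and \eqref{eq:Vbds}. In either case,
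\begin{equation}\label{eq:newosc}
|\nb u_{q+1}(x)-\nb u_{q+1}(y)|\leq\big(CN^s\tau^{1/(2\al)}+o(1)\big)\de^{1/2}.
\end{equation}

By \eqref{eq:Nlarge} we can fix $N\geq N_0$ so that $CN^{-2p}\leq\si\tau/3$ in \eqref{eq:newerr} and $CN^s\tau^{1/(2\al)}\leq\si\tau^{1/2}/2$ in \eqref{eq:newosc}. We then require $C_N\de_*^{1/2}\leq\si\tau/3$, and finally take $\ell_0$ small. This proves \eqref{H2} and \eqref{H3} for $q+1$, and closes the induction.

\subsection{Regularity of the Limit}

By \eqref{H4}, the maps $u_q$ converge in $C^1$ to a map $\tilde u$ with
\[
|\nb\tilde u-\nb u_q|\leq2C_1\de_q^{1/2},\qquad|\tilde u-u|\leq2C_1\ell_0.
\]
We take $C_*=2C_1$ and $\ell_0\leq\epsilon/(2C_1)$. By \eqref{H1} and \eqref{H2}, we have $\tilde u=u$ outside $\supp\varphi$ and $d\tilde u^2=G$. If $\ell_{q+1}<|x-y|\leq\ell_q$, then \eqref{H3} gives
\[
|\nb\tilde u(x)-\nb\tilde u(y)|\leq(1+4C_1)\de_q^{1/2}\leq(1+4C_1)\Big(\frac{\de_0}{\tau}\Big)^{1/2}\Big(\frac{|x-y|}{\ell_0}\Big)^\al.
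\]
Since $\nb\tilde u$ is bounded, it follows that $\tilde u\in C^{1,\al}$. This proves Proposition~\ref{prop:local}. \qed

\section{Proof of the Main Theorem}\label{sec:mainproof}

We prove the following statement, which applies in every codimension.

\begin{thm}\label{thm:general}
Let $(p,s)$ be admissible in codimension $d-n\geq1$, and let $0<\al<p/(p+s)$. Let $g$ be a metric of class $C^{2\al}$ on $M$. Then every smooth short embedding $v:M\to\R^d$ is a uniform limit of isometric embeddings of class $C^{1,\al}$.
\end{thm}

The starting point is the Nash--Kuiper theorem \cite{Nash54,Kui}, in the following form. If $g'$ is a smooth metric on $M$ and $d>n$, then every smooth embedding $v:M\to\R^d$ with $dv^2<g'$ is a uniform limit of $C^1$ embeddings $u$ with $du^2=g'$.

\begin{proof}
Since $g$ is continuous, $M$ is covered by the interiors of finitely many closed coordinate balls $\Omega_1,\dots,\Omega_J$ in which $|g-\Id|\leq\si/2$. Choose smooth functions $\varphi_i\geq0$, supported in these interiors and with no common zero. After dividing each by $(\sum_j\varphi_j^r)^{1/r}$, we have $\sum_i\varphi_i^r=1$.

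Fix $\de_0\leq\min(\de_*,1/10)$ so small that $dv^2<(1-\de_0)g$ and $2JC_*\de_0^{1/2}\leq1/4$. Apply the Nash--Kuiper theorem with a smooth metric uniformly close to $(1-\de_0)g$, and approximate the resulting map in $C^1$ by a smooth one. We obtain a smooth embedding $u^{(0)}$, as close to $v$ in $C^0$ as we wish, such that
\[
h:=\de_0^{-1}\big(g-(du^{(0)})^2\big)
\]
satisfies $|h-\Id|\leq\si$ in each $\Omega_i$. The tensor $h$ is of class $C^{2\al}$.

We apply Proposition~\ref{prop:local} in $\Omega_1,\dots,\Omega_J$ in turn, with $\varphi=\varphi_i$ in $\Omega_i$. This produces maps $u^{(i)}\in C^{1,\al}(M;\R^d)$ with
\[
(du^{(i)})^2=g-\de_0\Big(\sum_{j>i}\varphi_j^r\Big)h.
\]
Each of these metrics is of class $C^{2\al}$ and lies between $\frac12\Id$ and $2\,\Id$ in every chart, so the hypotheses hold at each step. The last map $u=u^{(J)}$ is isometric, and in particular an immersion.

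It remains to see that $u$ is injective. The difference $u-u^{(0)}$ is bounded by $J\epsilon$, and by the choice of $\de_0$ it is $\frac14$-Lipschitz for the distance of $g$. Since $u^{(0)}$ is a smooth embedding with $(du^{(0)})^2\geq g/2$, there are $\kappa,\kappa'>0$, independent of $\epsilon$, such that
\[
|u^{(0)}(x)-u^{(0)}(y)|\geq\begin{cases}\frac12\dist_g(x,y)&\text{if }\dist_g(x,y)\leq\kappa,\\ \kappa'&\text{otherwise.}\end{cases}
\]
Hence $u$ is injective as soon as $2J\epsilon<\kappa'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In case (i) the pair $(1,2)$ is admissible, and $p/(p+s)=1/3$. In case (ii) the pair $(p,p+1)$ is admissible for every $p$, and $p/(2p+1)\to1/2$. In case (iii), take $p=\lfloor4\al/(1-\al)\rfloor+1$. Then $\al<p/(p+4)$, and
\[
n+2np\leq\frac{3+5\al}{1-\al}\,n\leq d,
\]
so $(p,4)$ is admissible. In all three cases $d\geq2n$. By Whitney's theorem \cite{Whi}, $M$ has a smooth embedding into $\R^d$, and a small multiple of it is short. Theorem~\ref{thm:general} now applies.
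\end{proof}

\appendix
\section{Appendix}

We record two known obstructions. The first is a form of K\"all\'en's observation \cite{Kal} that $\beta/2$ cannot be exceeded, and the second is the classical count for the Gauss equation. Both rest on the following identity, valid for any smooth map $U$ with $G=dU^2$:
\begin{equation}\label{eq:curv}
\pr_{jk}G_{il}+\pr_{il}G_{jk}-\pr_{ik}G_{jl}-\pr_{jl}G_{ik}=2\big(\pr_{ik}U\cdot\pr_{jl}U-\pr_{il}U\cdot\pr_{jk}U\big).
\end{equation}

\begin{prop}\label{prop:kallen}
Let $0<\beta<2$ and $\beta/2<\al<1$. Every manifold of dimension $n\geq2$ carries a metric of class $C^\beta$ that has no isometric immersion of class $C^{1,\al}$ into any Euclidean space.
\end{prop}

\begin{proof}
Take a metric equal to $\Id+|x_1|^\beta e_2\otimes e_2$ near the origin of a chart. Suppose that $u\in C^{1,\al}$ is isometric. Apply \eqref{eq:curv} to $U=u_\ell$, for which $G=g_\ell-\Com_\ell(u)$, with $i=k=1$ and $j=l=2$. By \eqref{eq:moll} and \eqref{eq:com}, near the origin
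\[
\big|\pr_{11}\big(|x_1|^\beta\big)_\ell\big|\leq C\ell^{2\al-2}.
\]
At the point $x=\ell te_1$ the left hand side equals $\ell^{\beta-2}|m''(t)|$, where $m(x_1)$ is the mollification of $|x_1|^\beta$ at scale $1$. The function $m$ tends to $+\infty$ in both directions, so $m''(t)\neq0$ for some $t$. Letting $\ell\to0$ gives $2\al\leq\beta$, a contradiction.
\end{proof}

\begin{prop}\label{prop:gauss}
If $0\leq d-n<n(n-1)/6$, then every $n$-manifold carries a smooth metric that has no isometric immersion of class $C^{1,1}$ into $\R^d$.
\end{prop}

\begin{proof}
By approximation, \eqref{eq:curv} holds in the sense of distributions for maps of class $C^{1,1}$. Let $u$ be such a map, isometric for a smooth metric. The tangential part of $\pr_{ij}u$ is given by the Christoffel symbols, so the Gauss equation
\[
R_{ijkl}=\sum_{a=1}^{d-n}\big((B_a)_{ik}(B_a)_{jl}-(B_a)_{il}(B_a)_{jk}\big)
\]
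holds almost everywhere in a chart, with symmetric matrices $B_a$. The right hand side is a polynomial map on a space of dimension $(d-n)n(n+1)/2$. This is less than $n^2(n^2-1)/12$, the dimension of the space of algebraic curvature tensors. The image therefore lies in a proper algebraic subset. Every algebraic curvature tensor is the curvature at the origin of some smooth metric. If we choose one outside that subset, the Gauss equation has no solution at any point near the origin.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sharp}]
Part (a) follows from Theorem~\ref{thm:main}(iii), the trivial bound $d(n,\al)\geq n$, Proposition~\ref{prop:gauss}, and Nash's theorem \cite{Nash56} that every smooth closed Riemannian $n$-manifold has a smooth isometric embedding in dimension $n(3n+11)/2$. Part (b) follows from Theorem~\ref{thm:main}(i) with $\al=\beta/2$, Proposition~\ref{prop:kallen}, and the fact that $\R\mathrm{P}^n$ does not embed in $\R^{2n-1}$ when $n$ is a power of $2$ \cite[\S11]{MS}.
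\end{proof}

\end{document}
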